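\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rmd}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The eigenvalue problem for the anharmonic oscillators of type ADE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To a simple Lie algebra of type A, D or E, the ODE/IM correspondence attaches a first order system with potential $x^{hM}-E$, and one spectral determinant for each node of the Dynkin diagram. Beyond rank one these eigenvalue problems are in general nonselfadjoint. Their eigenvalues are known to satisfy Bethe ansatz equations, and they have long been expected to form the ground state solution, with all roots on the positive real axis. We prove this for all three types and every $M>0$: the eigenvalues are positive and simple, and their quantum numbers are consecutive. The proof rests on a zero-free theorem for strings of type ADE, which extends an argument used by Kohlenberg, Lundmark and Szmigielski for the cubic string.
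\end{abstract}

\section{Introduction}

This paper is about the eigenvalues of the first order system
\begin{equation}\label{eq:osc}
\Psi'+\Bigl(\frac{\ell}{x}+e_++\sigma_a\,(x^{hM}-E)\,e_0\Bigr)\Psi=0,\qquad x>0,
\end{equation}
which we call the anharmonic oscillator of type ADE. The underlying Lie algebra $\g$ is simple and simply laced, with Coxeter number $h$. The element $e_+$ is the sum of the simple root vectors, and $e_0$ is a lowest root vector. The unknown $\Psi$ takes values in the fundamental module $V_a$, and the sign $\sigma_a$ alternates along the Dynkin diagram. The parameters are a number $M>0$ and a real element $\ell$ of the Cartan subalgebra with
\begin{equation}\label{eq:range}
\alpha_b(\ell)>-1\quad\text{for every simple root $\alpha_b$}.
\end{equation}
Up to a factor, \eqref{eq:osc} has one solution that decays fastest as $x\to\infty$. The coefficient of its leading singularity at $x=0$ is an entire function $Q_a(E)$, the spectral determinant, whose zeros are the eigenvalues. We first recall how the problem arose and what has been known about it.

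For $\g=\mathfrak{sl}_2$ the system is the radial Schr\"odinger equation with potential $x^{2M}+l(l+1)x^{-2}$, and \eqref{eq:range} reads $l>-1/2$. Dorey and Tateo \cite{DT99} and Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ} found that its eigenvalues solve the Bethe ansatz equations of the quantum KdV model. This is the ODE/IM correspondence. For $\g=\mathfrak{sl}_n$, $a=1$ and $\ell=0$ one gets instead
\begin{equation}\label{eq:scalar}
(-1)^n\psi^{(n)}=(x^{nM}-E)\psi,\qquad \psi(0)=0,
\end{equation}
with $\psi$ the fastest decaying solution, and this is not selfadjoint when $n\ge3$. The correspondence was extended to $n=3$ in \cite{DT00}, to all $n$ in \cite{Suzuki,DDT00}, and to the classical Lie algebras in \cite{DDMST}. Sun \cite{Sun} studied it in the form \eqref{eq:osc}, and Masoero, Raimondo and Valeri \cite{MRV} proved that the functions $Q_a$ satisfy the Bethe equations for every simply laced $\g$.

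The Bethe equations have many solutions. The oscillator is supposed to give the ground state, which is singled out by two properties: its roots lie on the positive real axis, and their quantum numbers leave no gaps. The situation has been as follows.
\begin{center}
\begin{tabular}{c|c|c}
 & \textsc{Bethe equations} & \textsc{Reality of the roots}\\ \hline
$A_1$ & \cite{DT99,BLZ} & selfadjointness\\ \hline
$A_n$, $n\ge2$ & \cite{DT00,Suzuki,DDT00,MRV} & expected\\ \hline
$D_n$, $E_6$, $E_7$, $E_8$ & \cite{DDMST,Sun,MRV} & expected
\end{tabular}
\end{center}
In rank one the real solutions of the Bethe equations have been studied rigorously by Avila \cite{Avila} and by Conti and Masoero \cite{CM}. In higher rank the two properties have served as working hypotheses since the first papers, where they were tested numerically and used to pass to nonlinear integral equations. Apart from special cases that happen to be selfadjoint or explicitly solvable, we know of no proof, even for \eqref{eq:scalar} with $n=3$.

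We prove both properties for every simply laced $\g$, every $M>0$ and every $\ell$ satisfying \eqref{eq:range}. Theorem~\ref{thm:main} states that the zeros of each $Q_a$ are positive and simple, and that the $k$th one has quantum number $k-\frac12$. For $M\ge1$ it follows that the Bethe equations, with these quantum numbers and the leading asymptotics, determine the spectrum.

The idea comes from the cubic string $-\phi'''=zm\phi$. Kohlenberg, Lundmark and Szmigielski \cite[Theorems 3.3 and 3.5]{KLS} use a quadratic identity that connects the solutions at $z$ with those at $-z$. If $z$ belongs to the spectrum, then $-z$ lies on the half-axis where the solutions are positive. The residues of the Weyl function can therefore never vanish, and a deformation of the string determines their sign. Strings of any type ADE have such an identity, with the solutions at $-z$ taken at the neighbouring nodes of the Dynkin diagram. We run the deformation argument at all nodes simultaneously. Applied to \eqref{eq:osc}, it confines the eigenvalues to the sector $|\arg E|\le\pi/(M+1)$, from which the Bethe equations can take over.

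Three further ideas are borrowed. For the oscillator, the quadratic identity is the $\Psi$-system of \cite{DDMST,MRV}. Comparing the moduli of the two sides of a Bethe equation is the device used by Dorey, Dunning and Tateo \cite{DDT01} and by Shin \cite{Shin} for $\mathcal{PT}$-symmetric Schr\"odinger operators. Following Bethe roots in a parameter with fixed quantum numbers goes back at least to Yang and Yang \cite{YY}.

We treat strings first, then construct the spectral determinants, and finally locate their zeros. The paper is self-contained except for textbook material and a theorem of Kostant quoted in Appendix~A. In particular, we rederive what we need from \cite{MRV}. The oscillators attached to twisted affine algebras are not considered.

\section{The string of type ADE}

From now on $\g$ has rank at least two, so $h\ge3$. The letters $a,b$ denote nodes of the Dynkin diagram, and $b\sim a$ means that they are adjacent. Let $e_a,f_a$ be Chevalley generators, $\h$ the Cartan subalgebra and $\omega_a$ the fundamental weights. The word ``real'' refers to the real form generated by the $e_a$ and $f_a$, and $e_0\neq0$ is taken real. Define $\rho\in\h$ by $\alpha_a(\rho)=1$ for all $a$, and put $\rho_a=\omega_a(\rho)$. Then
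\begin{equation}\label{eq:basic}
[\rho,e_+]=e_+,\qquad[\rho,e_0]=(1-h)e_0,\qquad\sum_{b\sim a}\omega_b=2\omega_a-\alpha_a .
\end{equation}

Let $v_a$ be the highest weight vector of $V_a$. For $Y\in V_a$, let $A(Y)$ and $B(Y)$ be the coefficients of $v_a$ and $f_av_a$ in the weight decomposition of $Y$. Thus $A(e_+Y)=B(Y)$ and $A(e_0Y)=0$. We write
\[
\langle Y,Y'\rangle=A(Y)B(Y')-B(Y)A(Y'),\qquad
\Sigma=\{\kappa\in\C:|\arg\kappa|\le\pi/h\}\cup\{0\}.
\]

Lemma~\ref{lem:cyclic} in Appendix~A supplies the signs $\sigma_a$, together with numbers $\lambda_a>0$ such that
\begin{equation}\label{eq:PF}
\sum_{b\sim a}\lambda_b=2\cos(\pi/h)\,\lambda_a .
\end{equation}
The number $\lambda_a$ is the eigenvalue of $\Lambda_a=e_++\sigma_ae_0$ on $V_a$ with the largest real part. It is simple, and its eigenvector $u_a$ is real, with $A(u_a)=1$ and $B(u_a)=\lambda_a$. By \eqref{eq:basic}, the vector $u_a(\kappa)=\kappa^{\rho_a-\rho}u_a$ is an eigenvector of $e_++\sigma_a\kappa^he_0$ with eigenvalue $\kappa\lambda_a$. It is a polynomial in $\kappa$, with $u_a(0)=v_a$.

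\begin{definition}
A \emph{string} consists of a smooth function $r>0$ on $\R$, with a real primitive $S$, and a smooth real $\h$-valued function $H$ that vanishes on some half-line $t\ge T$. Let $Y_a(t,\kappa)$ be the solution of
\begin{equation}\label{eq:string}
\dot Y=-\bigl(r(t)(e_++\sigma_a\kappa^he_0)+H(t)\bigr)Y
\end{equation}
that equals $\rme^{-\kappa\lambda_aS(t)}u_a(\kappa)$ for $t\ge T$. Put $A_a=A(Y_a)$ and $B_a=B(Y_a)$.
\end{definition}

These functions are entire in $\kappa$ and real for real $\kappa$. The spectral parameter is $z=\kappa^h$. For $\g=\mathfrak{sl}_3$, $r=m^{1/3}$ and $H=-(\dot r/r)\rho$, the system is a cubic string with density $m$.

\begin{theorem}\label{thm:identity}
Let $\kappa>0$ and $\kappa_\pm=\rme^{\pm\rmi\pi/h}\kappa$. Then
\begin{equation}\label{eq:identity}
\bigl\langle Y_a(t,\kappa_-),Y_a(t,\kappa_+)\bigr\rangle
=2\rmi\,\kappa\lambda_a\sin(\pi/h)\prod_{b\sim a}A_b(t,\kappa).
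\end{equation}
\end{theorem}

\begin{proof}
The vector $v_a\wedge f_av_a$ spans the weight space of $\bigwedge^2V_a$ with weight $2\omega_a-\alpha_a$, and all other weights are lower. By \eqref{eq:basic} there is a module map $\pi_a:\bigwedge^2V_a\to\bigotimes_{b\sim a}V_b$ that sends it to $\otimes v_b$. The coefficient of $\otimes v_b$ in $\pi_a(Y\wedge Y')$ is $\langle Y,Y'\rangle$.

Since $\sigma_a\kappa_\pm^h=\sigma_b\kappa^h$ for $b\sim a$, the two functions
\[
\pi_a\bigl(Y_a(t,\kappa_-)\wedge Y_a(t,\kappa_+)\bigr)\qquad\text{and}\qquad\bigotimes_{b\sim a}Y_b(t,\kappa)
\]
solve the same linear system. For $t\ge T$, by \eqref{eq:PF}, both lie in the eigenspace of $e_++\sigma_b\kappa^he_0$ for the eigenvalue $\kappa\sum_{b\sim a}\lambda_b$. This eigenspace is one-dimensional, because each $\lambda_b$ is simple and has strictly the largest real part. The two solutions are therefore proportional. The coefficients of $\otimes v_b$ for $t\ge T$ show that the factor is $\lambda_a(\kappa_+-\kappa_-)$.
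\end{proof}

\begin{theorem}\label{thm:zerofree}
For all $a$ and $t$, the function $A_a(t,\kappa)$ has no zeros in $\Sigma$. If $\kappa>0$, then $A_a(t,\kappa)>0$ and $B_a(t,\kappa)\ge0$.
\end{theorem}

\begin{proof}
Fix $t_0<T$. The function $\kappa^{\rho-\rho_a}Y_a$ solves $\dot Y=-(\kappa r\Lambda_a+H)Y$. Lemma~\ref{lem:infty} in Appendix~B thus gives
\begin{equation}\label{eq:largekappa}
A_a=\rme^{-\kappa\lambda_aS}\bigl(1+O(1/\kappa)\bigr),\qquad
B_a=\kappa\lambda_a\,\rme^{-\kappa\lambda_aS}\bigl(1+O(1/\kappa)\bigr)
\end{equation}
as $\kappa\to\infty$ in $\Sigma$, uniformly for $t\ge t_0$. At $\kappa=0$ the solution is a positive multiple of $v_a$, so $A_a(t,0)>0$ and $B_a(t,0)=0$.

Suppose that some $A_a$ vanishes in $[t_0,T]\times\Sigma$. By \eqref{eq:largekappa} the zeros of all the $A_a$ in this set form a compact set. Let $t_*$ be the largest value of $t$ that occurs in it; then $t_*<T$. No $A_b(t_*,\cdot)$ can vanish in the interior of $\Sigma$, since by Hurwitz's theorem such a zero would persist for $t$ slightly larger than $t_*$. Hence $A_a(t_*,\kappa_\pm)=0$ for some $a$, some $\kappa>0$ and one of the signs, and by complex conjugation for both signs. The left-hand side of \eqref{eq:identity} then vanishes, so $A_b(t_*,\kappa)=0$ for some $b\sim a$. This is a zero in the interior of $\Sigma$, a contradiction. It also follows that $A_a>0$ for $\kappa\ge0$.

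Consider now the Weyl function $W_a=B_a/A_a$ for fixed $t$. It is real for $\kappa\ge0$, and \eqref{eq:identity} gives
\[
\Im W_a(\kappa_+)=\frac{\kappa\lambda_a\sin(\pi/h)\prod_{b\sim a}A_b(\kappa)}{|A_a(\kappa_+)|^2}>0 .
\]
Since $W_a=O(\kappa)$ at infinity, the Phragm\'en--Lindel\"of principle shows that $\Im W_a\ge0$ for $0\le\arg\kappa\le\pi/h$. So $W_a$ is nondecreasing on the positive axis, and $W_a(0)=0$.
\end{proof}

\begin{remark}
As a function of $z=\kappa^h$, the Weyl function is thus holomorphic off the negative axis, with nonnegative imaginary part in the upper half-plane. This is the counterpart of the statement in \cite{KLS} that all residues have the same sign.
\end{remark}

\section{The spectral determinants}

We return to \eqref{eq:osc}, and put
\[
\eta=\ell+\rho,\quad\eta_a=\omega_a(\eta),\quad\beta_a=\alpha_a(\eta),\quad
\mu=\frac{M+1}{hM},\quad\phi=\frac{\pi}{M+1}.
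\]
Condition \eqref{eq:range} says that $\beta_a>0$. Note that $\beta_a=2\eta_a-\sum_{b\sim a}\eta_b$ and $\mu(\pi-\phi)=\pi/h$. The substitution $x=\rme^t$, $\Psi=x^\rho\Phi$ turns \eqref{eq:osc} into the case $\xi=1$, $\zeta=-E$ of
\begin{equation}\label{eq:system}
\dot\Phi=-(\eta+e_++\sigma_aPe_0)\Phi,\qquad P=\xi\,\rme^{h(M+1)t}+\zeta\,\rme^{ht}.
\end{equation}
It is useful to let $\xi$ vary too. Call $(\xi,\zeta)\ne(0,0)$ \emph{admissible} if $\xi$ and $\zeta$ are assigned arguments in $[-\pi,\pi]$ that differ by less than $\pi$. We use the moduli and the arguments as coordinates on the set of such pairs.

For an admissible pair, $r=P^{1/h}$ takes values in $\Sigma\setminus\{0\}$, and $Y=r^\rho\Phi$ satisfies
\begin{equation}\label{eq:balanced}
\dot Y=-(r\Lambda_a+H)Y,\qquad H=\eta-(\dot r/r)\rho .
\end{equation}
The functions $\dot r/r$, $H$ and $\dot H$ are bounded, and $|r|\ge c\,\rme^t$ for $t\ge0$. These bounds are locally uniform in $(\xi,\zeta,M,\ell)$. Lemmas \ref{lem:infty} and~\ref{lem:origin} therefore justify the following definition.

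\begin{definition}
For admissible $(\xi,\zeta)$, let $S(t)=\int_{-\infty}^tr\,\rmd t$, and let $F_a(t;\xi,\zeta)$ be the solution of \eqref{eq:system} with $\rme^{\lambda_aS}r^\rho F_a\to u_a$ as $t\to+\infty$. Put
\[
D_a(\xi,\zeta)=\lim_{t\to-\infty}\rme^{\eta_at}A\bigl(F_a(t;\xi,\zeta)\bigr),\qquad D_a(\zeta)=D_a(1,\zeta).
\]
\end{definition}

By the same lemmas, $F_a$ and $D_a$ are continuous in $(\xi,\zeta,M,\ell)$. They are holomorphic in each of $\xi$ and $\zeta$ where that variable is nonzero and its argument lies in $(-\pi,\pi)$. Uniqueness gives, for real $s$,
\begin{equation}\label{eq:scaling}
\begin{aligned}
F_a(t;\rme^{h(M+1)s}\xi,\rme^{hs}\zeta)&=F_a(t+s;\xi,\zeta),\\
D_a(\rme^{h(M+1)s}\xi,\rme^{hs}\zeta)&=\rme^{-\eta_as}D_a(\xi,\zeta).
\end{aligned}
\end{equation}
Since $F_a$ is entire in $t$, the first relation continues analytically to
\begin{equation}\label{eq:rotation}
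F_a(t;z,z\zeta)=F_a\Bigl(t+\frac{\log z}{h(M+1)};\,1,\,z^{M/(M+1)}\zeta\Bigr),\qquad\zeta>0,\quad|\arg z|\le\pi .
\end{equation}

\begin{proposition}\label{prop:positive}
Let $\xi,\zeta\ge0$, not both zero. Then $D_a(\xi,\zeta)>0$, and $D_a(z\xi,z\zeta)\ne0$ whenever $z\neq0$ and $|\arg z|<\pi$. Moreover,
\begin{equation}\label{eq:psi}
\bigl\langle F_a(t;\rme^{-\rmi\pi}\xi,\rme^{-\rmi\pi}\zeta),F_a(t;\rme^{\rmi\pi}\xi,\rme^{\rmi\pi}\zeta)\bigr\rangle
=2\rmi\lambda_a\sin\frac\pi h\,\prod_{b\sim a}A\bigl(F_b(t;\xi,\zeta)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Let $r$, $S$ and $H$ belong to the pair $(\xi,\zeta)$. Choose a smooth real function $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Then $r$ and $\chi(t-n)H$ form a string; call its solutions $Y_a^{(n)}$. The error bound in Lemma~\ref{lem:infty} is uniform in $n$, so
\[
\kappa^{-\rho_a}r^{-\rho}\,Y_a^{(n)}(t,\kappa)\longrightarrow F_a(t;\kappa^h\xi,\kappa^h\zeta)
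\]
locally uniformly for $\kappa\in\Sigma\setminus\{0\}$. Theorem~\ref{thm:identity} with $\kappa=1$ gives \eqref{eq:psi}; the powers of $r$ match because $\sum_{b\sim a}\rho_b=2\rho_a-1$.

Theorem~\ref{thm:zerofree} gives $B(F_a(t;\xi,\zeta))\ge0$, and hence
\[
\frac{\rmd}{\rmd t}\bigl(\rme^{\eta_at}A(F_a)\bigr)=-\rme^{\eta_at}B(F_a)\le0 .
\]
As $A(F_a)>0$ for large $t$, it follows that $A(F_a)>0$ for all $t$ and that $D_a(\xi,\zeta)>0$. Finally, $D_a(z\xi,z\zeta)$ is obtained from functions without zeros in $|\arg z|<\pi$ by the two limits $n\to\infty$ and $t\to-\infty$. Neither limit vanishes at $z=1$, so Hurwitz's theorem applies to both.
\end{proof}

The normalization of $F_a$ involves $S$, which is branched at $\zeta=0$. To obtain entire functions we take $\xi=1$ and keep only the growing terms of $S$:
\[
S_*(t,\zeta)=\sum_{0\le k\le\mu}\binom{1/h}{k}\zeta^k\,\frac{\rme^{hM(\mu-k)t}}{hM(\mu-k)} .
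\]
If $\mu$ is an integer, the last fraction is to be replaced by $t$ when $k=\mu$. For any $\zeta\in\C$, Lemma~\ref{lem:infty} applies to \eqref{eq:balanced} on the half-line where $\rme^{hMt}\ge2|\zeta|$, and there $r$ has a primitive of the form $S_*+o(1)$.

\begin{definition}
Let $\Phi_a(t,E)$ be the solution of \eqref{eq:system}, with $\xi=1$ and $\zeta=-E$, for which $\rme^{\lambda_aS_*}r^\rho\Phi_a\to u_a$ as $t\to+\infty$. The \emph{spectral determinant} is
\[
Q_a(E)=\lim_{t\to-\infty}\rme^{\eta_at}A(\Phi_a(t,E))=\lim_{x\to0}x^{\omega_a(\ell)}A(x^\rho\Phi_a).
\]
\end{definition}

The function $\Phi_a$ is entire in $(t,E)$, and $Q_a$ is entire and real on the real axis. For $|\arg\zeta|<\pi$ we have
\begin{equation}\label{eq:QD}
\Phi_a(t,-\zeta)=\rme^{\lambda_aI(\zeta)}F_a(t;1,\zeta),\qquad Q_a(-\zeta)=\rme^{\lambda_aI(\zeta)}D_a(\zeta),
\end{equation}
where $I(\zeta)=\lim_{t\to\infty}(S-S_*)$. If $\mu\notin\Z$, this is the finite part of a beta integral:
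\begin{equation}\label{eq:I}
I(\zeta)=I_0\,\zeta^\mu,\qquad I_0=\frac{\Gamma(1+\frac1{hM})\,\Gamma(-\mu)}{\Gamma(-\frac1h)} .
\end{equation}

\begin{proposition}\label{prop:Q}
\begin{enumerate}
\item[(i)] We have $Q_a(0)>0$, and all zeros of $Q_a$ lie in the sector $|\arg E|\le\phi$.
\item[(ii)] There is a constant $C_a>0$ such that $D_a(\zeta)=C_a\zeta^{-\eta_a/h}(1+o(1))$ as $\zeta\to\infty$. This is uniform for $|\arg\zeta|\le\pi-\delta$, for any $\delta>0$, and locally uniform in $(M,\ell)$.
\item[(iii)] On any disc in the $E$-plane, and locally in $(M,\ell)$, the function $Q_a$ agrees up to a zero-free holomorphic factor with a function that is holomorphic in $E$ and continuous in $(E,M,\ell)$.
\item[(iv)] If $\mu<1$, then $Q_a(E)=Q_a(0)\prod_k(1-E/E_{a,k})$, where the product runs over the zeros and converges absolutely.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We have $Q_a(0)=D_a(1,0)>0$. By \eqref{eq:rotation} and Proposition~\ref{prop:positive}, $D_a(z^{M/(M+1)}\zeta)\ne0$ for $\zeta>0$ and $|\arg z|<\pi$. So $D_a$ has no zeros with $|\arg\zeta|<\pi-\phi$.

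(ii) By \eqref{eq:scaling},
\[
D_a(\zeta)=|\zeta|^{-\eta_a/h}D_a\bigl(|\zeta|^{-M-1},\zeta/|\zeta|\bigr).
\]
The last factor tends uniformly to $D_a(0,\zeta/|\zeta|)$. Again by \eqref{eq:scaling}, and analytic continuation, $D_a(0,\zeta)=C_a\zeta^{-\eta_a/h}$ with $C_a=D_a(0,1)>0$.

(iii) Normalize the solution with the primitive $\int_{t_1}^tr\,\rmd t$, for a fixed large $t_1$, in place of $S_*$.

(iv) By Hadamard's theorem it suffices to show that $|Q_a(E)|\le\exp(CR^\mu)$ for large $R=|E|$. Define $t_0<t_1$ by $R\,\rme^{ht_0}=1$ and $\rme^{hMt_1}=2R$. Lemma~\ref{lem:infty} gives $|\Phi_a(t_1,E)|\le\exp(CR^\mu)$. For $t\le t_1$ we have $|P|\le3\varrho^h$, where $\varrho=R^{1/h}\rme^t$. On $[t_0,t_1]$ the function $\varrho^\rho\Phi_a$ thus solves a system whose matrix is $O(\varrho)$, and $\int_{t_0}^{t_1}\varrho\,\rmd t=O(R^\mu)$. Gronwall's inequality carries the bound to $t_0$. Since $\int_{-\infty}^{t_0}|P|\,\rmd t\le3/h$, Lemma~\ref{lem:origin} carries it to the limit $t\to-\infty$.
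\end{proof}

The next relation contains the Bethe equations of \cite{MRV}. Its form also records multiplicities, and it needs no genericity assumption on $\ell$.

\begin{theorem}\label{thm:TQ}
If $\mu\notin\Z$, there is an entire function $T_a$ such that
\begin{equation}\label{eq:TQ}
\begin{aligned}
T_a(E)Q_a(E)={}&\rme^{-\rmi\phi\beta_a/h}\,Q_a(\rme^{-2\rmi\phi}E)\prod_{b\sim a}Q_b(-\rme^{\rmi\phi}E)\\
&+\rme^{\rmi\phi\beta_a/h}\,Q_a(\rme^{2\rmi\phi}E)\prod_{b\sim a}Q_b(-\rme^{-\rmi\phi}E).
\end{aligned}
\end{equation}
\end{theorem}

\begin{proof}
Put $q=\rme^{\rmi(\pi-\phi)}$ and $\Phi_a^{[k]}=\Phi_a(t+\rmi k\phi/h,\,q^kE)$. This function solves \eqref{eq:system} with $P$ replaced by $(-1)^kP$. For $E<0$, equations \eqref{eq:rotation}--\eqref{eq:I} give
\begin{equation}\label{eq:psi2}
\bigl\langle\Phi_a^{[-1]},\Phi_a^{[1]}\bigr\rangle=2\rmi\lambda_a\sin(\pi/h)\prod_{b\sim a}A\bigl(\Phi_b^{[0]}\bigr).
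\end{equation}
Indeed, the exponential factors in \eqref{eq:QD} cancel, by \eqref{eq:PF} and because $\mu(\pi-\phi)=\pi/h$. By analyticity \eqref{eq:psi2} holds for all $(t,E)\in\C^2$, so all superscripts in it may be shifted by $\pm1$. We insert the two shifted relations into the elementary identity
\[
A\bigl(\Phi_a^{[0]}\bigr)\bigl\langle\Phi_a^{[-2]},\Phi_a^{[2]}\bigr\rangle
=A\bigl(\Phi_a^{[2]}\bigr)\bigl\langle\Phi_a^{[-2]},\Phi_a^{[0]}\bigr\rangle
+A\bigl(\Phi_a^{[-2]}\bigr)\bigl\langle\Phi_a^{[0]},\Phi_a^{[2]}\bigr\rangle ,
\]
multiply by $\rme^{(3\eta_a-\beta_a)t}$, and let $t\to-\infty$. By Lemma~\ref{lem:origin},
\[
\rme^{\eta_bt}A\bigl(\Phi_b^{[k]}\bigr)\to\rme^{-\rmi k\phi\eta_b/h}Q_b(q^kE).
\]
The same lemma, applied to the solution $\Phi_a^{[-2]}\wedge\Phi_a^{[2]}$ in $\bigwedge^2V_a$, shows that $\rme^{(2\eta_a-\beta_a)t}\langle\Phi_a^{[-2]},\Phi_a^{[2]}\rangle$ tends to an entire function of $E$. Since $q^2=\rme^{-2\rmi\phi}$ and $q^{-1}=-\rme^{\rmi\phi}$, the result is \eqref{eq:TQ}.
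\end{proof}

\section{The location of the eigenvalues}

We first rewrite \eqref{eq:TQ} near the positive axis in a form that is continuous in $M$. Put
\begin{equation}\label{eq:c}
c_a=\frac{\lambda_a\,\Gamma(1+\frac1{hM})}{|\Gamma(-\frac1h)|\,\Gamma(1+\mu)}>0 ,
\end{equation}
so that $\pi c_a=\lambda_aI_0\sin\pi\mu$ when $\mu\notin\Z$. Choose $\delta>0$ smaller than $2\phi$, $\pi-\phi$ and $\pi/(2\mu)$. For $|\arg E|<\delta$ define
\begin{equation}\label{eq:N}
N_a(E)=\rme^{\rmi\pi c_aE^\mu-\rmi\phi\beta_a/h}\,D_a(\rme^{\rmi(\pi-2\phi)}E)\prod_{b\sim a}D_b(\rme^{\rmi\phi}E),
\end{equation}
and let $N_a^*(E)=\overline{N_a(\bar E)}$.

\begin{lemma}\label{lem:divide}
For every $M>0$, the quotient $(N_a+N_a^*)/Q_a$ is holomorphic in $|\arg E|<\delta$.
\end{lemma}

\begin{proof}
By \eqref{eq:PF} and the relation $\mu(\pi-\phi)=\pi/h$,
\[
\lambda_a\sin\mu(\pi-2\phi)+\sum_{b\sim a}\lambda_b\sin\mu\phi=\lambda_a\sin\pi\mu .
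\]
For $\mu\notin\Z$ it follows from \eqref{eq:QD} and \eqref{eq:I} that the two terms on the right of \eqref{eq:TQ} are $N_a$ and $N_a^*$, multiplied by one and the same factor $\exp(\mathrm{const}\cdot E^\mu)$ with a real constant. The case $\mu\in\Z$ follows by continuity in $M$, using Proposition~\ref{prop:Q}(iii) and Hurwitz's theorem.
\end{proof}

\begin{lemma}\label{lem:large}
There is a number $R$, which can be chosen locally uniformly in $(M,\ell)$, such that all zeros of $Q_a$ with $|E|\ge R$ are positive and simple.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:Q}(ii) there are no large zeros outside the sector $|\arg E|\le\delta/4$. In the sector $|\arg E|\le\delta/2$ the same asymptotic formula gives $N_a/N_a^*=\rme^{2\pi\rmi\widetilde Z_a}$ for large $|E|$, where $\widetilde Z_a$ is holomorphic, is real on the real axis, and satisfies
\begin{equation}\label{eq:Zasymp}
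\widetilde Z_a(E)=c_aE^\mu-\eta_a/h+o(1).
\end{equation}
The constant term arises from $\phi\beta_a+(\pi-2\phi)\eta_a+\phi\sum_{b\sim a}\eta_b=\pi\eta_a$. By Cauchy's estimates,
\[
\frac{\partial\Im\widetilde Z_a}{\partial\arg E}=\Re\bigl(E\widetilde Z_a'(E)\bigr)>0
\]
for large $|E|$ with $|\arg E|\le\delta/4$. The zeros of $N_a+N_a^*$ in this region are therefore real and simple, and Lemma~\ref{lem:divide} applies.
\end{proof}

\begin{definition}
Suppose that all zeros of all the $Q_b$ are positive, so that $N_a(E)\ne0$ for $E\ge0$. The \emph{counting function} is the continuous branch
\[
Z_a(E)=\frac1\pi\arg N_a(E),\qquad E\ge0,\qquad Z_a(0)=-\frac{\beta_a}{h(M+1)} .
\]
Its value at a zero of $Q_a$ is the \emph{quantum number} of that zero.
\end{definition}

By Lemma~\ref{lem:divide}, quantum numbers lie in $\Z+\frac12$. On the set of parameters for which it is defined, $Z_a$ is continuous in $(E,M,\ell)$. It coincides with $\widetilde Z_a$ for large $E$, since each $\arg D_b$ extends continuously to the cut plane from the value $0$ on the positive axis. So \eqref{eq:Zasymp} holds for $Z_a$, locally uniformly in the parameters. If $\mu<1$, Proposition~\ref{prop:Q}(iv) gives, with principal values,
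\begin{equation}\label{eq:Zsum}
\pi Z_a(E)=-\frac{\phi\beta_a}{h}+\sum_l\arg\Bigl(1-\frac{\rme^{-2\rmi\phi}E}{E_{a,l}}\Bigr)
+\sum_{b\sim a}\sum_l\arg\Bigl(1+\frac{\rme^{\rmi\phi}E}{E_{b,l}}\Bigr).
\end{equation}

\begin{proposition}\label{prop:base}
Let $M>1$ and $\ell=0$. Then the zeros of each $Q_a$ are positive and simple, and their quantum numbers are $\frac12,\frac32,\frac52,\dots$ in increasing order.
\end{proposition}

\begin{proof}
Here $\mu<1$ and $\phi<\pi/2$. By Lemma~\ref{lem:large} there are only finitely many nonreal zeros, and they occur in conjugate pairs. Suppose that there is one, and let $E_*$, a zero of $Q_a$, have the largest argument among the zeros of all the $Q_b$. For any zero $E_{b,l}$, Proposition~\ref{prop:Q}(i) shows that $w=E_*/E_{b,l}$ satisfies $0\le\arg w\le2\phi<\pi$. Hence
\begin{align*}
|1-\rme^{2\rmi\phi}w|^2-|1-\rme^{-2\rmi\phi}w|^2&=4\sin2\phi\,\Im w\ge0,\\
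|1+\rme^{-\rmi\phi}w|^2-|1+\rme^{\rmi\phi}w|^2&=4\sin\phi\,\Im w\ge0,
\end{align*}
and neither $1-\rme^{2\rmi\phi}w$ nor $1+\rme^{-\rmi\phi}w$ vanishes. The first inequality is strict for the zero $\bar E_*$ of $Q_a$. By the product formula, the second term on the right of \eqref{eq:TQ} has strictly larger modulus than the first at $E=E_*$. This is impossible, since their sum is zero. So all zeros are real, and by Proposition~\ref{prop:Q}(i) they are positive.

Every term of the sums in \eqref{eq:Zsum} has positive derivative, so $Z_a'>0$. Since $N_a+N_a^*=2|N_a|\cos\pi Z_a$ on the positive axis, the zeros of $Q_a$ are simple. Also $Z_a(0)>-\frac12$, so their quantum numbers form an increasing subsequence of $\frac12,\frac32,\dots$.

It remains to see that no value is missed. Let $n(E)$ be the number of zeros in $(0,E]$, and let $\hat n(E)=\lfloor Z_a(E)+\frac12\rfloor$. Then $n\le\hat n$, and a missed value would give $n\le\hat n-1$ for large $E$. For $\zeta>0$ the product formula reads
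\begin{equation}\label{eq:count}
\log\frac{Q_a(-\zeta)}{Q_a(0)}=\int_0^\infty\frac{\zeta\,n(E)}{E(E+\zeta)}\,\rmd E .
\end{equation}
The difference $\hat n-Z_a$ is a bounded periodic function of $Z_a$ with mean zero. By \eqref{eq:Zasymp} its averages over the intervals $[E,2E]$ tend to zero. With $\hat n$ in place of $n$, the integral in \eqref{eq:count} is therefore
\[
\frac{\pi c_a}{\sin\pi\mu}\,\zeta^\mu-\frac{\eta_a}{h}\log\zeta+o(\log\zeta),\qquad\zeta\to\infty .
\]
By \eqref{eq:QD} and Proposition~\ref{prop:Q}(ii), the left-hand side of \eqref{eq:count} has this same expansion. A missed value would lower it by at least $(1+o(1))\log\zeta$. Hence $n=\hat n$.
\end{proof}

A last deformation removes the restrictions on $M$ and $\ell$.

\begin{theorem}\label{thm:main}
Let $\g$ be of type A, D or E and of rank at least two. Let $M>0$, and let $\ell$ be real and satisfy \eqref{eq:range}. Then, for every node $a$, the zeros of $Q_a$ are simple and form an infinite sequence $0<E_{a,1}<E_{a,2}<\cdots$, with
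\begin{equation}\label{eq:labels}
Z_a(E_{a,k})=k-\tfrac12,\qquad k=1,2,\dots .
\end{equation}
In particular, $c_aE_{a,k}^\mu=k-\frac12+\eta_a/h+o(1)$ as $k\to\infty$.
\end{theorem}

\begin{proof}
Join $(2,0)$ to $(M,\ell)$ by a line segment; it stays in the allowed range of parameters. Call a point of the segment good if the conclusion holds there for all $a$. The initial point is good by Proposition~\ref{prop:base}. By Proposition~\ref{prop:Q}(iii), Hurwitz's theorem governs the motion of the zeros in bounded sets.

The good points form a closed set. At a limit of good points all zeros lie in $[0,\infty)$, and they are positive because $Q_a(0)>0$. The counting functions are thus defined at the limit, and they converge locally uniformly. By \eqref{eq:labels} and \eqref{eq:Zasymp} each $E_{a,k}$ stays bounded, so we may pass to a subsequence along which all of them converge. Their limits are the zeros of the limiting function, counted with multiplicity, and they satisfy \eqref{eq:labels}. Two of them cannot coincide, because their quantum numbers differ.

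The good points also form an open set. Near a good point, the zeros with $|E|\ge R$ are positive and simple by Lemma~\ref{lem:large}. We may take $R$ different from the moduli of the zeros at the good point. The finitely many zeros with $|E|<R$ then remain simple, and they remain real since $Q_a$ is real on the real axis. So all zeros are positive and simple on an interval around the good point. On this interval the quantum number of a zero is continuous and lies in $\Z+\frac12$, so it is constant. By \eqref{eq:Zasymp} a zero with fixed quantum number stays bounded. Every zero can therefore be followed over the whole interval, in both directions, and \eqref{eq:labels} persists.

Thus the whole segment is good. The last assertion follows from \eqref{eq:labels} and \eqref{eq:Zasymp}.
\end{proof}

For $M>1/(h-1)$ we have $\mu<1$, and by \eqref{eq:Zsum} equation \eqref{eq:labels} is the logarithmic Bethe system
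\begin{equation}\label{eq:bethe}
\sum_{l\ge1}\arg\Bigl(1-\rme^{-2\rmi\phi}\frac{E_{a,k}}{E_{a,l}}\Bigr)
+\sum_{b\sim a}\sum_{l\ge1}\arg\Bigl(1+\rme^{\rmi\phi}\frac{E_{a,k}}{E_{b,l}}\Bigr)
=\pi\Bigl(k-\frac12\Bigr)+\frac{\phi\beta_a}{h}.
\end{equation}
The monotonicity exploited in rank one in \cite{Avila} now gives an exact quantization rule.

\begin{corollary}
If $M\ge1$, the eigenvalues are the only positive solution of \eqref{eq:bethe} such that $E_{a,k}\sim(k/c_a)^{1/\mu}$ as $k\to\infty$, for every $a$.
\end{corollary}

\begin{proof}
Let $E'_{a,k}$ be another such solution. The ratios $E'_{a,k}/E_{a,k}$ tend to $1$. If one of them exceeds $1$, their maximum is attained at some $(a,k)$. Then $E'_{a,k}/E'_{b,l}\ge E_{a,k}/E_{b,l}$ for all $(b,l)$, with strict inequality for large $l$. Since $\phi\le\pi/2$, the terms of the first sum in \eqref{eq:bethe} are nondecreasing functions of these quotients, and those of the second are strictly increasing. So \eqref{eq:bethe} cannot hold at $(a,k)$ for both solutions. Interchanging the two solutions excludes ratios below $1$.
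\end{proof}

\begin{remark}
For $M=1/h$ and $\ell=0$, the system \eqref{eq:osc} depends only on $x-E$, and its fastest decaying solutions are the Airy functions of type ADE introduced in \cite{MRV}. Theorem~\ref{thm:main} shows that their highest weight components, which are entire functions, have only simple negative zeros.
\end{remark}

\appendix

\section{Some facts about the cyclic element}

We use the following theorem of Kostant \cite{Kostant}. The cyclic element $\Lambda=e_++e_0$ is regular semisimple, and the automorphism $\gamma=\exp(2\pi\rmi\,\mathrm{ad}\,\rho/h)$, which multiplies $\Lambda$ by $\rme^{2\pi\rmi/h}$, acts on the centralizer $\h'$ of $\Lambda$ as a Coxeter element. We also use that all Coxeter elements are conjugate, that $1$ is not among their eigenvalues, that $\rme^{2\pi\rmi/h}$ is a simple eigenvalue, and that the Perron--Frobenius eigenvalue of the Dynkin diagram is $2\cos(\pi/h)$; see \cite{Humphreys}. The lemma below is essentially contained in \cite{MRV}. We prove it in the form needed here.

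\begin{lemma}\label{lem:cyclic}
There are signs $\sigma_a$, with $\sigma_b=-\sigma_a$ for $b\sim a$, and numbers $\lambda_a>0$ satisfying \eqref{eq:PF}, such that $\Lambda_a=e_++\sigma_ae_0$ has the following properties.
\begin{enumerate}
\item[(i)] It is diagonalizable on $V_a$, and $\lambda_a$ is a simple eigenvalue. Every other eigenvalue $\lambda$ satisfies $\Re\kappa(\lambda_a-\lambda)>0$ for all $\kappa$ in the interior of $\Sigma$.
\item[(ii)] The eigenvector $u_a$ for $\lambda_a$ can be chosen real, with $A(u_a)=1$ and $B(u_a)=\lambda_a$.
\item[(iii)] $\h\subset[\Lambda_a,\g]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Colour the nodes alternately by $s_a=\pm1$, and let $(\lambda_a)$ be a positive solution of \eqref{eq:PF}. Choose simple roots $\alpha_a'$ and coroots $h_a'$ for $\h'$, labelled by means of an inner automorphism, and put
\[
X=\sum_a\lambda_a\rme^{\rmi\pi s_a/(2h)}h'_a .
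\]
Let $w_s$ be the product of the simple reflections of colour $-s$, and let a bar denote conjugation of the coordinates with respect to the $h_a'$. Equation \eqref{eq:PF} gives
\begin{equation}\label{eq:plane}
w_sX=\rme^{\rmi\pi s/h}\bar X,\qquad
\Re\alpha_b'(\rme^{\rmi\vartheta}X)=2\lambda_b\sin\frac\pi h\,\sin\Bigl(\frac{\pi}{2h}-s_b\vartheta\Bigr).
\end{equation}
In particular $w_-w_+X=\rme^{2\pi\rmi/h}X$. We may choose the simple roots so that $\gamma$ acts as $w_-w_+$. After rescaling $(\lambda_a)$ we then have $\Lambda=cX$ with $|c|=1$.

Put $X_a=\rme^{-\rmi\pi s_a/(2h)}X$. The highest weight of $V_a$ takes the value $\lambda_a$ on $X_a$. Every other weight arises from it by subtracting $\alpha_a'$ and possibly further simple roots. By \eqref{eq:plane}, the inequality in (i) holds for $X_a$ when $0\le s_a\arg\kappa<\pi/h$. Since $w_{s_a}X_a=\bar X_a$, the spectrum of $X_a$ is symmetric about the real axis, and the inequality holds in the other half of the sector too.

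The spectrum is also invariant under rotation by $2\pi/h$, so its convex hull is the regular $h$-gon with a vertex at $\lambda_a$. Now $\Lambda=\kappa_aX_a$ with $\kappa_a=c\,\rme^{\rmi\pi s_a/(2h)}$, and $\Lambda$ is real. The rotated polygon is thus symmetric about the real axis, which means that $\sigma_a=\kappa_a^h$ equals $\pm1$. These signs alternate, and $X_a=\kappa_a^{-1}\Lambda$ is conjugate to $\Lambda_a$ by \eqref{eq:basic}. This proves (i).

The eigenline for $\lambda_a$ is the highest weight line of a Borel subalgebra containing $\Lambda_a$. By the Bruhat decomposition this subalgebra is $\mathrm{Ad}(nw)\mathfrak b_+$, with $n$ lower unipotent and $w$ in the Weyl group. The element $\mathrm{Ad}(n^{-1})\Lambda_a$ belongs both to $e_++\mathfrak b_-$ and to $\mathrm{Ad}(w)\mathfrak b_+$, which forces $w=1$. Hence $u_a=nv_a$ has $A(u_a)=1$. It is real because $\lambda_a$ is real and simple, and $B(u_a)=A(\Lambda_au_a)=\lambda_a$. This proves (ii).

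Finally, $\gamma$ fixes $\h$ pointwise and has no fixed vector in $\h'$. So $\h$ lies in the orthogonal complement of $\h'$ for the Killing form, which is $[\Lambda,\g]$. The same argument applies with $-e_0$ in place of $e_0$, and (iii) follows.
\end{proof}

\section{Two lemmas on asymptotic integration}

The first lemma is a version of Levinson's theorem with an explicit error bound.

\begin{lemma}\label{lem:infty}
Let $r$ and $H$ be $C^1$ functions on a half-line $t\ge t_0$, with values in $\Sigma\setminus\{0\}$ and $\h$ respectively. Let $S$ be a primitive of $r$, and suppose that
\[
\varepsilon(t)=\sup_{s\ge t}\frac{|H(s)|}{|r(s)|}+\int_t^\infty\frac{|H|^2+|\dot H|+|H|\,|\dot r/r|}{|r|}\,\rmd s
\]
tends to zero as $t\to\infty$. Then $\dot Y=-(r\Lambda_a+H)Y$ has exactly one solution in $V_a$ with $\rme^{\lambda_aS}Y\to u_a$. There are constants $c,C>0$, independent of $r$ and $H$, such that
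\[
|\rme^{\lambda_aS(t)}Y(t)-u_a|\le C\varepsilon(t)\qquad\text{whenever }\varepsilon(t)\le c .
\]
If $r$, $H$ and $S$ depend continuously or holomorphically on parameters, and $\varepsilon(t)\to0$ locally uniformly in them, then $Y$ depends on them in the same way.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cyclic}(iii) we can choose $K(t)\in\g$, linear in $H(t)$, with $[\Lambda_a,K]=-H$. Where $\varepsilon$ is small, put $Y=\rme^{-\lambda_aS}(1+K/r)\,y$. Then
\[
\dot y=-\bigl(r(\Lambda_a-\lambda_a)+L\bigr)y,\qquad
L=\Bigl(1+\frac Kr\Bigr)^{-1}\Bigl(\frac{HK}{r}+\frac{\rmd}{\rmd t}\frac Kr\Bigr),
\]
and $\int_t^\infty|L|\,\rmd s\le C\varepsilon(t)$. For $s\ge t$ the difference $S(s)-S(t)$ lies in the convex cone $\Sigma$. By Lemma~\ref{lem:cyclic}(i), the operators
\[
U(t,s)=\exp\bigl((S(s)-S(t))(\Lambda_a-\lambda_a)\bigr)
\]
are therefore bounded by a fixed constant. A solution tends to $u_a$ if and only if it is bounded and satisfies
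\[
y(t)=u_a+\int_t^\infty U(t,s)L(s)y(s)\,\rmd s .
\]
For small $\varepsilon(t)$ this equation is a contraction, which gives existence, uniqueness and the bound. By Gronwall's inequality the backward evolution of $y$ is uniformly bounded. So $Y$ is the locally uniform limit, as $T\to\infty$, of the solutions with $Y(T)=\rme^{-\lambda_aS(T)}u_a$. This gives the dependence on parameters.
\end{proof}

\begin{lemma}\label{lem:origin}
Let $V$ be a finite-dimensional module with a weight $\omega$ of multiplicity one, all other weights being lower. Let $\Phi$ solve \eqref{eq:system} in $V$, with any $\xi,\zeta\in\C$ and with all $\beta_b>0$. Then $\rme^{\omega(\eta)t}\Phi(t)$ tends to a vector of weight $\omega$ as $\Re t\to-\infty$. The convergence is uniform in horizontal strips, and locally uniform in the parameters and the initial data. For every real $t_0$, the norm of the limit is at most
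\[
C\,\rme^{\omega(\eta)t_0}|\Phi(t_0)|\exp\Bigl(C\int_{-\infty}^{t_0}|P|\,\rmd t\Bigr).
\]
\end{lemma}

\begin{proof}
The operator $G=\eta+e_+-\omega(\eta)$ is triangular. It annihilates the highest weight vector, and its remaining eigenvalues are negative. So $\rme^{sG}$ is bounded for $s\ge0$, and it tends to a projection onto the highest weight line. The function $y=\rme^{\omega(\eta)t}\Phi$ satisfies
\[
y(t)=\rme^{(t_0-t)G}y(t_0)+\sigma_a\int_t^{t_0}\rme^{(s-t)G}P(s)\,e_0\,y(s)\,\rmd s .
\]
Since $P$ is integrable at $-\infty$, Gronwall's inequality and dominated convergence prove the claims for real $t$. For bounded real $\tau$ we have $y(t+\rmi\tau)=(\rme^{-\rmi\tau G}+o(1))\,y(t)$ as $t\to-\infty$, which gives the same limit.
\end{proof}

\end{document}
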